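\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\newtheorem*{definition}{Definition}
\def\R{\mathbb R}\def\C{\mathbb C}\def\Z{\mathbb Z}\def\mS{\mathbb S}
\def\cE{\mathcal E}\def\cL{\mathcal L}\def\cV{\mathcal V}\def\cZ{\mathcal Z}
\def\cN{\mathcal N}\def\cC{\mathcal C}\def\cP{\mathcal P}
\def\ep{\varepsilon}\def\phi{\varphi}\def\la{\lambda}
\def\<{\langle}\def\>{\rangle}

\begin{document}

\title{Eigenspinors of constant length in a spin-conformal class in dimensions three and four}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $M$ be a compact spin manifold of dimension $n=3$ or $4$ which is not a homotopy sphere. We show that the spinorial Yamabe equation
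$$D\phi=\la|\phi|^{2/(n-1)}\phi$$
has a non-trivial solution in \emph{every} conformal class on $M$, for some real $\la$. No strict inequality for the B\"ar--Hijazi--Lott invariant is assumed, and the mass endomorphism may vanish identically. On homotopy spheres the same holds under a condition on the zeros of the Green function.

The solution is found by a min-max argument above the energy of one bubble. At such energies, non-minimizing solutions on the sphere could bubble off, and these have not been classified. We prove, in all dimensions, that each of them has at least $2^{[n/2]}$ positive Dirac eigenvalues below its own. Low-dimensional families can therefore avoid them.
\end{abstract}

{\bf Mathematics Classification:} 53C27, 58J50 (Primary), 35B33, 58E05 (Secondary)

\section{Introduction}

Let $M$ be a compact connected manifold of dimension $n\geq2$ without boundary, with a spin structure and a conformal class $[g_0]$. For $g\in[g_0]$ let $\la_1^+(g)$ be the smallest positive eigenvalue of the Dirac operator. By work of Lott \cite{Lott} and Ammann \cite{Am1}, the invariant
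$$\la^+_{\min}=\inf_{g\in[g_0]}\la_1^+(g)\,{\rm vol}(M,g)^{1/n}$$
is positive. The inequalities of Hijazi \cite{Hij} and B\"ar \cite{Baer1} show that its value on the round sphere $\mS^n$ is $\la_*:=\frac n2\,{\rm vol}(\mS^n)^{1/n}$. One always has $\la^+_{\min}\leq\la_*$, see \cite{Am1,AGHM}.

The associated Euler--Lagrange equation is the \emph{spinorial Yamabe equation}
\begin{equation}\label{eq.main}
D\phi=\la|\phi|^{2/(n-1)}\phi,\qquad \|\phi\|_{2n/(n-1)}=1,
\end{equation}
where $D=D_{g_0}$. A solution becomes an eigenspinor of constant length for the metric $|\phi|^{4/(n-1)}g_0$. This metric is smooth off the zero set of $\phi$, which has Hausdorff dimension at most $n-2$ \cite{BMW}.

Ammann \cite{Am2} proved that \eqref{eq.main} has a solution with $\la=\la^+_{\min}$ if
\begin{equation}\label{eq.strict}
\la^+_{\min}<\la_*,
\end{equation}
and that the analogous statement holds for the first negative eigenvalue. Much of the later work is devoted to verifying \eqref{eq.strict}. It holds if $D$ is invertible, $g_0$ is conformally flat near a point, and the mass endomorphism has a positive eigenvalue there \cite{AHM}. Generic non-vanishing of the mass endomorphism is the subject of \cite{Her,ADHH}. Perturbations of the round sphere and the role of the Weyl tensor are studied in \cite{IX,SX}. There is, however, no positive mass theorem for $D$: the mass endomorphism of a flat torus is zero. The recent article \cite{WX} lists the general validity of \eqref{eq.strict} as an open problem.

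We solve \eqref{eq.main} in dimensions $3$ and $4$ without deciding \eqref{eq.strict}. If $D$ is invertible, let $G(x,y):\Sigma_yM\to\Sigma_xM$ be its Green function, and put
$$Z_y:=\{x\neq y\mid G(x,y)\text{ is not invertible}\}.$$

\begin{theorem}\label{theo.main}
Let $M$ be a compact connected spin manifold of dimension $n\in\{3,4\}$, and let $[g_0]$ be any conformal class on $M$.
\begin{enumerate}[\rm(A)]
\item If $M$ is not a homotopy sphere, then \eqref{eq.main} has a solution $\phi\in C^2$ for some $\la\in\R$.
\item If in addition $D$ is invertible, then one can achieve $0<|\la|<3^{1/n}\la_*$. If $M$ is not simply connected, one can achieve $0<|\la|<2^{1/n}\la_*$.
\item Let $M$ be a homotopy sphere with $D$ invertible. Suppose that for one point $x_0$ the set $Z_{x_0}$ is empty if $n=3$, or countably $1$-rectifiable (for example finite) if $n=4$. Then \eqref{eq.main} has a solution with $0<|\la|<3^{1/n}\la_*$.
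\end{enumerate}
\end{theorem}

For $n=4$ the sign of $\la$ can be reversed by the chirality operator. For $n=3$ it is reversed by a change of orientation. If $D$ has a kernel, then (A) is trivial with $\la=0$.

When \eqref{eq.strict} fails, there need not be a minimizer, and we look for a saddle point. For scalar equations this is the method of Bahri and Coron \cite{BC}. It relies on the maximum principle: one works with positive functions, so that only standard bubbles occur. For spinors, any solution on $\mS^n$ may occur as a bubble \cite{Iso}. The solutions of least energy are classified in \cite{Am2,BMW}, and they are separated from the others by an energy gap \cite{Xu}. For $n\geq 3$ the others are not classified. Our second theorem replaces the maximum principle. Throughout, $N:=2^{[n/2]}$.

\begin{theorem}\label{theo.sphere}
Let $n\geq2$, and let $\phi\neq0$ solve $D\phi=|\phi|^{2/(n-1)}\phi$ on $\mS^n$. Put $g:=|\phi|^{4/(n-1)}g_{\rm can}$. Then either $g$ is a round metric of radius $n/2$ and $\phi$ is a Killing spinor for it, or $D_g$ has at least $N$ eigenvalues in $(0,1)$, counted with multiplicity.
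\end{theorem}

Thus every non-standard bubble has at least $2N$ real unstable directions. As in the Morse index estimates of Lazer and Solimini \cite{LS}, families with fewer parameters can be moved past such bubbles. It remains to find a Bahri--Coron argument with few parameters. Two bubbles attract each other wherever the Green function is invertible. This suffices if $\pi_1(M)\neq0$, because loops can avoid $Z_{x_0}$. In a simply connected $4$-manifold, essential $2$-spheres may be forced to meet $Z_{x_0}$. There we use three bubbles, and a five-dimensional family in which two of them exchange their positions.

\begin{remark}
Our method leaves open the dimensions $n\geq5$ and the homotopy spheres that violate the condition in (C). It does not prescribe the sign of $\la$ for $n=3$, and it does not give $\la\neq0$ in the presence of harmonic spinors.
\end{remark}

The article is organized as follows. Section~\ref{sec.var} sets up the variational problem, and Section~\ref{sec.sphere} proves Theorem~\ref{theo.sphere}. Test metrics are constructed in Section~\ref{sec.test}. Sections~\ref{sec.almost} and~\ref{sec.def} analyze the loss of compactness and derive the deformation results. The main theorem is proved in Section~\ref{sec.proof}, and Section~\ref{sec.cmc} gives an application to hypersurfaces of constant mean curvature. The appendix contains a topological lemma.

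\section{The variational principle}\label{sec.var}

From now on $D$ is invertible. We write $\<\cdot,\cdot\>$ for the real part of the hermitian product, $(\cdot,\cdot)$ for its integral, and
$$p:=\frac{2n}{n-1},\qquad q:=\frac{2n}{n+1},\qquad E:=\la_*^n.$$
The operator $G:=D^{-1}$ is bounded from $L^q$ to $L^p$. For $\psi\in L^q$ we put
$$Q(\psi):=(G\psi,\psi),\qquad \cE(\psi):=\frac1E\left(\frac{\|\psi\|_q^2}{Q(\psi)}\right)^n,$$
with $\cE(\psi):=\infty$ if $Q(\psi)\leq0$. We call $\cE(\psi)$ the \emph{level} of $\psi$. The quotient $Q(\psi)/\|\psi\|_q^2$ is the conformally invariant functional of \cite{Am2}, written in the variable $\psi=D\phi$.

After scaling, a critical point of finite level satisfies
\begin{equation}\label{eq.dual}
G\psi=|\psi|^{q-2}\psi .
\end{equation}
Then $\phi=G\psi$ solves $D\phi=f\phi$ with $f=|\phi|^{2/(n-1)}$. A multiple of $\phi$ solves \eqref{eq.main} with $\la^n=E\,\cE(\psi)=\|\psi\|_q^q$. Such a $\phi$ is $C^2$. Indeed, write $f=f_1+f_2$ with $f_1$ small in $L^n$ and $f_2$ bounded. Inverting $1-Gf_1$ gives $\phi\in L^r$ for some $r>p$, and the regularity theory of \cite{Am2} applies.

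On $\mS^n$ one has
\begin{equation}\label{eq.S}
|Q(\psi)|\leq E^{-1/n}\|\psi\|_q^2\qquad\text{for all }\psi\in L^q .
\end{equation}
Ammann's theorem says that if \eqref{eq.S} fails on $M$, then \eqref{eq.main} has a solution with $0<|\la|<\la_*$. \emph{Hence we assume \eqref{eq.S} on $M$.}

\subsection{Generalized metrics}

A \emph{factor} is a function $0\leq f\in L^n$, $f\neq0$. It represents the generalized metric $f^2g_0$. The operator
$$T_f:=f^{1/2}Gf^{1/2}$$
is compact and self-adjoint on $L^2$. It depends on $f$ continuously in norm, uniformly on bounded sets. Up to unitary equivalence it depends only on $f^2g_0$. For smooth $f>0$ its eigenvalues are the reciprocals of the Dirac eigenvalues of $f^2g_0$, and in general we take this as the definition of the latter.

Let $\nu(f)\geq0$ be the $N$-th largest eigenvalue of $T_f$, in the max-min sense. If $f'\leq f$, then $T_{f'}=BT_fB$ with a self-adjoint contraction $B$, so $\nu(f')\leq\nu(f)$. We put
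$$\cL(f):=\frac{\int f^n}{E\,\nu(f)^n},\qquad
\cE(f,\eta):=\frac{\int f^n}{E}\left(\frac{\|\eta\|_2^2}{(T_f\eta,\eta)}\right)^n,$$
again with the value $\infty$ if the denominator is not positive. H\"older's inequality gives
\begin{equation}\label{eq.hoelder}
\cE(f^{1/2}\eta)\leq\cE(f,\eta).
\end{equation}
Every $\psi\neq0$ can be written as $f_\psi^{1/2}\eta_\psi$ with $f_\psi^n=|\eta_\psi|^2=|\psi|^q$, and then equality holds.

We also need the stability of \eqref{eq.hoelder}. Normalize $a=f^n$ and $b=|\eta|^2$ to have integral $1$. Then $|f^{1/2}\eta|^q=a^{1/(n+1)}b^{n/(n+1)}$. If the ratio of the two sides of \eqref{eq.hoelder} is close to $1$, this function has integral close to $1$. By strict concavity it is then $L^1$-close to $a$.

\subsection{Lifting of families}

In this subsection $n\in\{3,4\}$. The spinor bundle then has a parallel quaternionic structure commuting with $D$. We set
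$$\Gamma:={\rm Sp}(1),\ d_3:=4\quad\text{if }n=3,\qquad\qquad \Gamma:=\{1\},\ d_4:=7\quad\text{if }n=4.$$
Let $X$ and $Y$ be the unit spheres of $L^q$ and $L^2$, both divided by $\Gamma$, and let $X^c:=\{\psi\in X\mid\cE(\psi)<c\}$. All maps and families below are continuous.

\begin{lemma}\label{lem.lift}
Let $K$ be a finite simplicial complex with $\dim K\leq d_n$.
\begin{enumerate}[\rm(a)]
\item Let $(f_y)_{y\in K}$ be factors with $\cL(f_y)<\infty$, and let $\kappa>0$. Then there is a family $\eta_y\in Y$ with $\cE(f_y,\eta_y)<\cL(f_y)+\kappa$.
\item Let $\gamma:K\to X$ be such that every $y$ satisfies $\cE(\gamma(y))<c$ or $\cL(f_{\gamma(y)})<c$. Let $L\subset K$ be closed with $\gamma(L)\subset X^c$. Then $\gamma|_L$ extends to a map $K\to X^c$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose $\cL(f)<c$. The set $\{\eta\in Y\mid\cE(f,\eta)<c\}$ is given by an inequality $(T_f\eta,\eta)>b$ with $0<b<\nu(f)$. It deformation retracts to the unit sphere, modulo $\Gamma$, of the sum of the eigenspaces with eigenvalue greater than $b$. For $n=4$ this is a sphere of dimension at least $7$. For $n=3$ it is a quaternionic projective space, possibly a point. In both cases the set is $(d_n-1)$-connected. So (a) follows from Lemma~\ref{lem.select}.

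For (b), enlarge $L$ so that it contains all $y$ with $\cL(f_{\gamma(y)})\geq c$. Choose a closed neighborhood $L_1$ of $L$ with $\gamma(L_1)\subset X^c$. Consider the open set $\{(y,\eta)\mid\cE(f_{\gamma(y)},\eta)<c\}$. Over $L_1$ we replace its fibers by open balls of a fixed small radius around $\eta_{\gamma(y)}$. The resulting set is still open, so Lemma~\ref{lem.select} provides a section $\eta_y$. Interpolating along geodesics in the balls, we achieve $\eta_y=\eta_{\gamma(y)}$ on $L$. By \eqref{eq.hoelder}, the normalization of $f_{\gamma(y)}^{1/2}\eta_y$ is the required extension.
\end{proof}

\subsection{Comparison with Euclidean space}

Near a point of $M$ we use normal coordinates and a unitary trivialization in which $D=D_0+O(|z|)\partial+O(1)$. Here $D_0$ is the Euclidean Dirac operator. Let $G_0:L^q(\R^n)\to L^p(\R^n)$ be its inverse. Stereographic projection identifies $G_0$ with the operator $G$ of $\mS^n$.

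\begin{lemma}\label{lem.transplant}
Let $\zeta$ be a standard cut-off function, equal to $1$ on $B_{\sqrt r}$ and supported in $B_{2\sqrt r}$. If $\psi$ is supported in $B_r$, then, as $r\to0$,
$$\|G\psi-\zeta G_0\psi\|_{L^p(M)}+\|(1-\zeta)G_0\psi\|_{L^p(\R^n)}\leq o(1)\,\|\psi\|_q .$$
In particular, if $f$ is supported in $B_r$, then the values of $\nu(f)$ on $M$ and on $\R^n$ differ by $o(1)\|f\|_n$.
\end{lemma}

\begin{proof}
For $|z|\geq\sqrt r$ we have $|G_0\psi(z)|\leq C|z|^{1-n}r^{(n-1)/2}\|\psi\|_q$. So the $L^p$-norm of $G_0\psi$ on this region is $o(1)\|\psi\|_q$. Moreover
$$\|D(\zeta G_0\psi)-\psi\|_q\leq C\sqrt r\,\bigl(\|\partial G_0\psi\|_q+\|G_0\psi\|_p\bigr)+\|d\zeta\|_n\|G_0\psi\|_{L^p(|z|\geq\sqrt r)} .$$
This is $o(1)\|\psi\|_q$ by the Calder\'on--Zygmund and Sobolev inequalities. Now apply $G$.
\end{proof}

\section{The case of the sphere}\label{sec.sphere}

In this section $M=\mS^n$ and $n\geq2$. For a Lipschitz function $u\geq0$, $u\neq0$, we set $f:=u^{2/(n-1)}$ and
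$$j(u):=f^2u^2-\frac{n^2}{(n-1)^2}|du|^2-\frac{n^2}4u^2,\qquad J(u):=\int j(u).$$
The next lemma uses Killing spinors as test spinors for a conformal metric, as Agricola and Friedrich \cite{AF} did on surfaces. The point here is to control the sign of the eigenvalues.

\begin{lemma}\label{lem.twistor}
If $J(u)>0$, then $\nu(f)>1$. If $J(u)\geq0$, then $\nu(f)\geq1$.
\end{lemma}

\begin{proof}
For each sign, the Killing spinors $\chi_0$ with $\nabla_v\chi_0=\mp\frac12v\cdot\chi_0$ form a space of complex dimension $N$. They have constant length, and $D\chi_0=\pm\frac n2\chi_0$. Put $\chi:=f^{n/2}\chi_0$ and
$$\xi:=\Bigl(\frac n{n-1}\,du\pm\frac n2u\Bigr)\cdot\chi_0,\qquad \beta:=fu\,\chi_0 .$$
Then $f^{1/2}\xi=D\chi$ and $\beta=f^{1/2}\chi$, so $T_f\xi=\beta$. For $\eta:=\xi+\beta$ this gives
$$(T_f\eta,\eta)-\|\eta\|_2^2=\|\beta\|_2^2-\|\xi\|_2^2+(T_f\beta,\beta)-(\xi,\beta).$$
We have $\|\beta\|_2^2-\|\xi\|_2^2=J(u)|\chi_0|^2$ and $(\xi,\beta)=\pm\frac n2|\chi_0|^2\int f^n$.

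To compute $(T_f\beta,\beta)=Q(f^{n/2+1}\chi_0)$, let $h$ be a real spherical harmonic with $\Delta h=\mu h$. Then
$$D(h\chi_0)=\pm\tfrac n2h\chi_0+dh\cdot\chi_0,\qquad D(dh\cdot\chi_0)=\mu h\chi_0\mp\tfrac{n-2}2dh\cdot\chi_0 .$$
Hence $G(h\chi_0)=(\pm a_\mu h+b_\mu\,dh)\cdot\chi_0$, with real numbers $a_\mu,b_\mu$ depending only on $\mu$. The term $dh\cdot\chi_0$ is pointwise orthogonal to $\chi_0$. Expanding $f^{n/2+1}$ in spherical harmonics, we obtain
$$(T_f\eta,\eta)-\|\eta\|_2^2=\bigl(J(u)\pm c\bigr)|\chi_0|^2,$$
where $c\in\R$ depends neither on $\chi_0$ nor on the sign. If $J(u)>0$, then for one of the two signs $T_f-1$ is positive definite on a space of dimension $N$. This proves the first claim. For the second, apply the first to $tu$ and let $t\searrow1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo.sphere}]
Put $u:=|\phi|$, so that $D\phi=f\phi$. Let $\cP$ be the twistor operator, so that $|\nabla\phi|^2=|\cP\phi|^2+\frac1nf^2u^2$. On $\{u>0\}$ set $\chi:=u^{-n/(n-1)}\phi$. We repeat the computation behind Hijazi's inequality.

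For a $1$-form $\omega$, the twistor component of $\omega\otimes\phi$ has squared length $\frac{n-1}n|\omega|^2u^2$. Its scalar product with $\cP\phi$ is $u\<du,\omega\>$. Therefore
$$R:=u^{2n/(n-1)}|\cP\chi|^2=|\cP\phi|^2-\frac n{n-1}|du|^2 .$$
Put $R:=0$ on $\{u=0\}$. Since $\<D^2\phi,\phi\>=f^2u^2$, the Schr\"odinger--Lichnerowicz formula gives, almost everywhere,
\begin{equation}\label{eq.bochner}
\frac{n-1}n\,j(u)=R-\frac12\,{\rm div}\,{\rm grad}\,u^2 .
\end{equation}
If $R\not\equiv0$, then $J(u)>0$, and Lemma~\ref{lem.twistor} yields the second alternative.

Suppose $R\equiv0$. Then $\chi$ is a twistor spinor on each component of $\{u>0\}$. Twistor spinors on connected open subsets of $\mS^n$ extend to $\mS^n$, because they correspond to parallel sections of a flat connection \cite{BFGK}. So $|\chi|^2=1/f$ is bounded on such a component, and hence $\phi$ has no zeros. By conformal covariance, $\phi$ is both a twistor spinor and an eigenspinor with eigenvalue $1$ for $g$. Thus it is a Killing spinor, and $g$ is Einstein with scalar curvature $4(n-1)/n$. Being conformally flat, $g$ has constant curvature $4/n^2$.
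\end{proof}

We call the factors of the first alternative \emph{round}. They satisfy $\int f^n=E$. On $\R^n$ they are the functions $n\ep/(\ep^2+|z-z_0|^2)$. We write $\vee$ for the pointwise maximum.

\begin{corollary}\label{cor.max}
If $f_1,f_2$ are round, then $\cL(f_1\vee f_2)<2$.
\end{corollary}

\begin{proof}
Each $u_i=f_i^{(n-1)/2}$ satisfies \eqref{eq.bochner} with $R=0$. For $u=u_1\vee u_2$, the distribution ${\rm div}\,{\rm grad}\,u^2$ contains in addition a non-negative measure on $\{u_1=u_2\}$. Hence $J(u)\geq0$, and so $\nu(f_1\vee f_2)\geq1$. Finally $\int(f_1\vee f_2)^n<2E$.
\end{proof}

\section{Test metrics}\label{sec.test}

We return to $M$, with $n\in\{3,4\}$. For $x\in M$ choose $g_x=h_x^2g_0$, smooth in $x$, with $h_x(x)=1$ and with vanishing Ricci curvature at $x$. Let $r$ be the $g_x$-distance from $x$, and fix a small $r_0>0$. For small $\ep>0$ we define
$$F:=\frac{n\ep}{\ep^2+r^2}\,1_{\{r\leq2r_0\}},\qquad f_x:=h_xF,\qquad \delta:=\ep^n|\log\ep| .$$
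All estimates in this section are uniform in the points of $M$. What matters about $\delta$ is that $\delta=o(\ep^{n-1})$.

\subsection{One bubble}

\begin{lemma}\label{lem.one}
We have $\int f_x^n=E+O(\delta)$. There is a linear map $a\mapsto\psi_{x,a}$ from $\Sigma_xM$ to spinor fields such that, for $|a|=1$:
\begin{enumerate}[\rm(i)]
\item $|\psi_{x,a}|\leq Cf_x^{(n+1)/2}$ and $\int f_x^{-1}|\psi_{x,a}|^2=nE+o(1)$;
\item $Q(\psi_{x,a})\geq\int f_x^{-1}|\psi_{x,a}|^2-C\delta$;
\item in normal coordinates, $\ep^{(n+1)/2}\psi_{x,a}(\ep z)$ converges locally uniformly to
$$n^{n/2+1}(1+|z|^2)^{-n/2-1}(1-z)\cdot a .$$
\end{enumerate}
In particular, $\nu(f_x)\geq1-C\delta$.
\end{lemma}

\begin{proof}
By conformal covariance we may work with $g_x$ and $F$. Let $z$ be normal coordinates, and extend $a$ by radial parallel transport. The linear term of $Da$ is a multiple of ${\rm Ric}(z)\cdot a$, so $Da=O(r^2)$. Hence both $\<z\cdot a,Da\>$ and the deviation of the volume density from $1$ have the form
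$$(\text{homogeneous cubic polynomial})+O(r^4).$$
Odd terms integrate to zero against radial functions, and $\int F^nr^4=O(\delta)$. This gives $\int F^n=E+O(\delta)$.

Let $\zeta$ be a radial cut-off function, equal to $1$ for $r\leq r_0$ and supported in $\{r<2r_0\}$. Put
$$\chi:=\ep^{1/2}\zeta F^{n/2}a,\qquad \xi:=F^{-1/2}D\chi,\qquad\beta:=F^{1/2}\chi=T_F\xi .$$
The region $r\geq r_0$ contributes $O(\ep^n)$ to $\|\xi\|_2^2$ and $\|\beta\|_2^2$. For $r\leq r_0$ we have
$$D\chi=-\ep^{-1}F\,z\cdot\chi+\ep^{1/2}F^{n/2}Da,$$
and therefore
$$|\xi|^2-|\beta|^2=\ep F^{n+1}\Bigl(\frac{r^2}{\ep^2}-1\Bigr)-2F^n\<z\cdot a,Da\>+\ep F^{n-1}|Da|^2 .$$
Inversion in the unit sphere shows $\int_{\R^n}(|z|^2-1)(1+|z|^2)^{-n-1}dz=0$. So the first term has integral $O(\delta)$. The second has integral $O(\delta)$ by parity, and the third has integral $O(\ep^n)$. Thus $\|\xi\|_2^2=\|\beta\|_2^2+O(\delta)$.

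Put $\eta^\pm:=\xi\pm\beta$. Then
$$(T_F\eta^+,\eta^+)-(T_F\eta^-,\eta^-)=4\|\beta\|_2^2=\|\eta^+\|_2^2+\|\eta^-\|_2^2+O(\delta).$$
By \eqref{eq.S}, which covers both signs, we have $\|T_F\|\leq1+C\delta$. Applying this to $\eta^-$ we get $(T_F\eta^+,\eta^+)\geq\|\eta^+\|_2^2-C\delta$. This is (ii) for $\psi_{x,a}:=F^{1/2}\eta^+=D\chi+F\chi$. Statements (i) and (iii) follow from the formula for $D\chi$.
\end{proof}

\subsection{Several bubbles}

Let $\cZ:=\{(x,y)\mid x\in Z_y\}$. The standard parametrix shows $|\nabla^jG(x,y)|\leq Cd^{1-n-j}$ for $j=0,1$, where $d=d(x,y)$. It also shows that, as $d\to0$, the map $d^{n-1}G(x,y)$ is asymptotic to a non-zero multiple of Clifford multiplication by a unit vector. So $\cZ$ is compact and disjoint from the diagonal.

\begin{proposition}\label{prop.two}
For every compact set $P\subset(M\times M)\setminus\cZ$ there is $\kappa>0$ such that, for small $\ep$,
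$$\cL(f_x\vee f_y)\leq2-\kappa\ep^{n-1}\qquad\text{for all }(x,y)\in P.$$
\end{proposition}

\begin{proof}
Put $f:=f_x\vee f_y$ and $d:=d(x,y)$. We first show that for unit spinors $a,b$, as $\ep/d\to0$,
\begin{equation}\label{eq.inter}
(G\psi_{y,b},\psi_{x,a})=c_n\ep^{n-1}\<G(x,y)b,a\>+o\bigl((\ep/d)^{n-1}\bigr),\qquad c_n>0 .
\end{equation}
Split each of the two spinors into an inner part, within distance $\sqrt{\ep d}$ of its center, and an outer part. By (i) and (iii), the inner part of $\psi_{x,a}$ has integral $\ep^{(n-1)/2}(c_n^{1/2}a+o(1))$, and its $L^1$-norm is $O(\ep^{(n-1)/2})$. On the product of the two inner regions the Green function equals $G(x,y)+o(d^{1-n})$. This yields the main term.

Next put $\rho_x:=\ep+d(x,\cdot)$. By (i), the image under $G$ of either part of $\psi_{y,b}$ is bounded by $C\ep^{(n-1)/2}\rho_y^{1-n}$. So the terms involving the outer part of $\psi_{x,a}$ are at most
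$$C\ep^n\int_{\rho_x\geq\sqrt{\ep d}}\rho_x^{-n-1}\rho_y^{1-n}\leq C(\ep/d)^{n-1/2}.$$
The remaining term is symmetric to these, and \eqref{eq.inter} follows.

Since $f\geq(f_xf_y)^{1/2}$, we also have
$$\int f^{-1}|\psi_{x,a}||\psi_{y,b}|\leq C\int(f_xf_y)^{n/2}\leq C(\ep/d)^n\log(d/\ep).$$
On $P$ the singular values of $G(x,y)$ are at least $c\,d^{1-n}$. Let $U$ be the unitary part of its polar decomposition. On the $N$-dimensional space of spinors $\psi=\psi_{x,Ub}+\psi_{y,b}$, the estimates above and (ii) give
$$Q(\psi)\geq\bigl(1+c'(\ep/d)^{n-1}\bigr)\int f^{-1}|\psi|^2,$$
provided that $d\geq R\ep$ with a large fixed $R$. Hence $\nu(f)\geq1+c'(\ep/d)^{n-1}$. As $\int f^n\leq2E+C\delta$, this proves the claim for $d\geq R\ep$.

Now consider a sequence with $\ep\to0$ and $d\leq R\ep$. After rescaling by $\ep$, a subsequence of the factors $f$ converges in $L^n$ to the maximum of two round factors. By Lemma~\ref{lem.transplant} and Corollary~\ref{cor.max}, the values $\cL(f)$ converge to a number less than $2$.
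\end{proof}

\begin{corollary}\label{cor.many}
Let $k\leq3$ and $f=t_1f_{x_1}\vee\dots\vee t_kf_{x_k}$, with $t_i\geq0$ and $\max t_i=1$.
\begin{enumerate}[\rm(a)]
\item $\cL(f)\leq E^{-1}\int f^n+C\delta\leq\sum t_i^n+C'\delta$.
\item Let $P$ be as above and let $\ep$ be small. If $(x_i,x_j)\in P$ for some $i\neq j$, then $\cL(f)<k$.
\end{enumerate}
\end{corollary}

\begin{proof}
Part (a) follows from Lemma~\ref{lem.one} and the monotonicity of $\nu$. For (b), put $t:=1-\kappa'\ep^{n-1}$ with $\kappa'$ small compared with $\kappa$. If some $t_l\leq t$, then (a) applies. Otherwise $\nu(f)\geq t\,\nu(f_{x_i}\vee f_{x_j})$, and thus
$$\cL(f)\leq t^{-n}\bigl(\cL(f_{x_i}\vee f_{x_j})+k-2+C\delta\bigr)<k. \qedhere$$
\end{proof}

\section{Almost solutions}\label{sec.almost}

\begin{definition}
An \emph{almost solution of energy $e$} is a sequence $\psi_i\in L^q$ with $G\psi_i-|\psi_i|^{q-2}\psi_i\to0$ in $L^p$ and $\|\psi_i\|_q^q\to e$.
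\end{definition}

Then $Q(\psi_i)\to e$, so \eqref{eq.S} implies that $e=0$ or $e\geq E$. The following lemma is a form of concentration-compactness; compare \cite{Iso}. It applies both to $M$ and to $\mS^n$.

\begin{lemma}\label{lem.split}
Every almost solution has a subsequence of the form
$$\psi_i=\psi+\psi_i^1+\dots+\psi_i^l+o(1)\qquad\text{in }L^q .$$
Here $\psi$ solves \eqref{eq.dual}, and the $\psi_i^j$ are almost solutions of energy at least $E$, supported in balls that shrink to distinct points. The energies add up to $e$.
\end{lemma}

\begin{proof}
Let $\psi$ be a weak limit. The operator $G$ is compact on $L^q$, so we may assume that $G\psi_i$ converges almost everywhere. By the equation we may then assume the same of $\psi_i$, and $\psi$ solves \eqref{eq.dual}. Put $\theta_i:=\psi_i-\psi$. The expression
$$|\psi_i|^{q-2}\psi_i-|\theta_i|^{q-2}\theta_i-|\psi|^{q-2}\psi$$
is bounded by $C|\psi|^{q-1}$, and so it tends to $0$ in $L^p$. Thus $\theta_i$ is an almost solution. By the Brezis--Lieb lemma its energy is $e-\|\psi\|_q^q$.

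Let $\mu$ be a weak limit of the measures $|\theta_i|^q$. For a smooth function $h$ we have
$$G(h\theta_i)-hG\theta_i=-G(dh\cdot G\theta_i)\to0\qquad\text{in }L^p .$$
Hence \eqref{eq.S} gives
$$\int h^2\,d\mu=\lim Q(h\theta_i)\leq E^{-1/n}\Bigl(\int|h|^q\,d\mu\Bigr)^{2/q}.$$
By approximation, every Borel set has measure $0$ or at least $E$. So $\mu$ is a finite sum of atoms of mass at least $E$. Restricting $\theta_i$ to slowly shrinking balls around the atoms gives the $\psi_i^j$. They are almost solutions by the commutator estimate.
\end{proof}

For $k\in\{2,3\}$ we consider the hypothesis
\begin{equation}\tag{H$_k$}
\text{\eqref{eq.S} holds, and \eqref{eq.dual} has no non-zero solution on $M$ of level less than $k$.}
\end{equation}
By a \emph{profile} we mean the $L^2$-normalization of a function $(\ep^2+d(x,\cdot)^2)^{-n/2}$ on $M$, where $x\in M$ and $0<\ep\leq1$.

\begin{proposition}\label{prop.alt}
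Assume {\rm(H$_k$)}, and let $\psi_i$ be an almost solution of energy $0<e<kE$. Then a subsequence satisfies one of the following.
\begin{enumerate}[\rm(i)]
\item $\lim\nu(f_{\psi_i})>1$.
\item $e=lE$ with an integer $l$, and $|\psi_i|^{q/2}=E^{1/2}(u_i^1+\dots+u_i^l)+o(1)$ in $L^2$. Here the $u_i^j$ are profiles whose pairwise scalar products tend to $0$.
\end{enumerate}
\end{proposition}

\begin{proof}
We first prove the same alternative on $\mS^n$, for all $e>0$, with the functions $E^{-1/2}f^{n/2}$, $f$ round, in place of profiles. We use induction on the integer part of $e/E$.

The statement is invariant under M\"obius transformations. By Hersch's lemma we may therefore assume that $|\psi_i|^q$ has its center of mass at $0\in\R^{n+1}$. In Lemma~\ref{lem.split} it is then impossible that $\psi=0$ and $l=1$. So each $\psi_i^j$ has energy at most $e-E$, and the induction hypothesis applies to it. If $\psi\neq0$, then Theorem~\ref{theo.sphere} shows that $\nu(f_\psi)>1$ or that $f_\psi$ is round.

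Up to $o(1)$ in $L^n$, the factor $f_{\psi_i}$ dominates the factor of each piece. So if one piece satisfies (i), then so does $\psi_i$. Otherwise (ii) holds, because the pieces have asymptotically disjoint supports.

On $M$ we apply Lemma~\ref{lem.split}. By (H$_k$) we have $\psi=0$. By Lemma~\ref{lem.transplant}, each $\psi_i^j$ is an almost solution on $\mS^n$, and the limit of $\nu$ is the same on both manifolds. A round function $E^{-1/2}f^{n/2}$ that concentrates in a shrinking ball agrees with a profile up to $o(1)$. We combine the pieces as before.
\end{proof}

\subsection{The location of one bubble}

Assume (H$_2$), and let $\psi_i\in X$ with $\cE(\psi_i)\to1$. By Ekeland's principle, $\psi_i$ is close to a multiple of an almost solution of energy $E$. By Lemma~\ref{lem.split}, $|\psi_i|^q$ subconverges to a Dirac measure. Embed $M$ in a Euclidean space, and project the center of mass of $|\psi|^q$ to the nearest point of $M$. For some $b_1\in(1,2)$ this defines a continuous map
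$$\ell:X^{b_1}\to M .$$
If $|\psi|^q$ is close to the Dirac measure at $x$, then $\ell(\psi)$ is close to $x$.

\subsection{The ordering of two bubbles}

Consider two profiles with parameters $(x,\ep)$ and $(y,\ep')$. Their scalar product tends to $0$ if and only if
$$\frac{d(x,y)^2+\ep^2+\ep'^2}{\ep\ep'}\to\infty .$$
This expression satisfies a multiplicative triangle inequality, up to a constant. Call two profiles \emph{linked} if their scalar product exceeds $1/3$. Then there is $\delta_0\in(0,1/6)$ such that any two profiles joined by a chain of at most three links have scalar product greater than $\delta_0$.

A \emph{representation} of $\psi\in X$ is an ordered pair $(u,u')$ of profiles with
$$\bigl\|\sqrt2\,|\psi|^{q/2}-u-u'\bigr\|_2<\delta_0,\qquad \int uu'<\delta_0 .$$
Let $\cV\subset X$ be the open set of all $\psi$ that have a representation.

Let $(u,u')$ and $(v,v')$ be two representations of $\psi$. Then $\int v(u+u')>2/3$. So $v$ is linked to $u$ or to $u'$, and by the choice of $\delta_0$ to exactly one of them. The profile $v'$ is linked to the other. Call the two representations equivalent if $v$ is linked to $u$. Again by the choice of $\delta_0$, this is an equivalence relation with two classes. Each representation remains valid on a neighborhood of $\psi$. The classes therefore form a double covering
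$$\widetilde\cV\to\cV .$$

\section{Deformation of low-dimensional families}\label{sec.def}

\begin{lemma}\label{lem.flow}
Assume {\rm(H$_k$)}. Let $1<c<k$ and $\rho>0$. Then there are $\tau\in(0,\rho)$ and a map $\Phi:X^{c+\tau}\to X^{c+\tau}$ with the following properties.
\begin{enumerate}[\rm(a)]
\item $\Phi$ does not increase $\cE$, it moves points by less than $\rho$, and it is the identity on $X^{c-\rho}$.
\item Every $\psi$ in the image of $\Phi$ satisfies
$$\cE(\psi)<c,\qquad\text{or}\qquad\cL(f_\psi)<c,\qquad\text{or}\qquad c=2\text{ and }\psi\in\cV .$$
\end{enumerate}
\end{lemma}

\begin{proof}
The function $\cE$ is $C^1$ where it is finite. We use the usual quantitative deformation lemma. Follow a $\Gamma$-equivariant unit pseudo-gradient field for time $\sqrt\tau$, cut off where $\cE\leq c-\rho$ or $\|d\cE\|\leq\tau^{1/4}$. For small $\tau$ this gives (a). Each end point either has level less than $c$, or lies within $O(\sqrt\tau)$ of a point with level in $[c,c+\tau]$ and $\|d\cE\|=O(\tau^{1/4})$.

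Suppose that (b) fails for a sequence $\tau\to0$. Rescale the offending end points $\psi_i$ so that $\|\psi_i\|_q^q=Q(\psi_i)$. They then form an almost solution of energy $cE$, and Proposition~\ref{prop.alt} applies. In case (i) we get $\lim\cL(f_{\psi_i})=c/\lim\nu(f_{\psi_i})^n<c$. In case (ii) we get $c=2$, and $\psi_i$ represents an element of $\cV$ for large $i$. Both are contradictions.
\end{proof}

\begin{proposition}\label{prop.push}
Assume {\rm(H$_k$)}, and let $k-1<b<k$. Let $K$ be a finite complex with $\dim K\leq d_n$, and let $L\subset K$ be closed. If $\gamma:K\to X^k$ satisfies $\gamma(L)\subset X^b$, then $\gamma|_L$ extends to a map $K\to X^b$.
\end{proposition}

\begin{proof}
Let $c$ be the infimum of $\max_K\cE\circ\gamma'$ over all extensions $\gamma':K\to X$ of $\gamma|_L$. Then $c<k$. Suppose $c\geq b$, so that $c$ is not an integer. Choose $\rho>0$ with $\gamma(L)\subset X^{c-\rho}$. Take $\tau$ and $\Phi$ from Lemma~\ref{lem.flow}, and an extension $\gamma'$ with values in $X^{c+\tau}$. Lemma~\ref{lem.lift}(b), applied to $\Phi\circ\gamma'$, yields an extension with values in $X^c$. This contradicts the definition of $c$.
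\end{proof}

\section{Proof of the main theorem}\label{sec.proofs}\label{sec.proof}

We may assume that $D$ is invertible and that \eqref{eq.S} holds. It then suffices to refute (H$_2$) or (H$_3$), because a solution of level less than $k$ gives $0<\la<k^{1/n}\la_*$. Fix $x_0\in M$ and write $Z:=Z_{x_0}$.

The Green function is quaternion-linear. For $n=3$ the fibers of $\Sigma M$ are quaternionic lines. For $n=4$ this is true for the fibers of $\Sigma^\pm M$, and $G$ interchanges the two bundles. So $Z$ is the zero set of one non-trivial harmonic spinor on $M\setminus\{x_0\}$, or the union of two such sets. By B\"ar's theorem on nodal sets \cite{Baer2}, the compact set $Z$ is countably $(n-2)$-rectifiable.

We make one observation for use in both steps below. Let $\alpha:S^m\to M$ be a map, and let $\eta_s$ satisfy $\cE(f_{\alpha(s)},\eta_s)<\cL(f_{\alpha(s)})+\kappa$. Let $\gamma(s)\in X$ be the normalization of $f_{\alpha(s)}^{1/2}\eta_s$. If $\ep$ and $\kappa$ are small, both sides of \eqref{eq.hoelder} are close to $1$. By stability, $|\gamma(s)|^q$ is then close to the Dirac measure at $\alpha(s)$. Hence
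\begin{equation}\label{eq.loc}
\gamma(S^m)\subset X^{b_1}\qquad\text{and}\qquad\ell\circ\gamma\simeq\alpha .
\end{equation}

\subsection{Two bubbles}

\begin{proposition}\label{prop.twostep}
Suppose that $\alpha:S^m\to M\setminus Z$ is not null-homotopic in $M$, and that $m+1\leq d_n$. Then {\rm(H$_2$)} is false.
\end{proposition}

\begin{proof}
Assume (H$_2$). The factors
$$tf_{\alpha(s)}\vee t'f_{x_0},\qquad s\in S^m,\quad t,t'\geq0,\quad\max(t,t')=1,$$
form a family over the cone $K=D^{m+1}$ on $S^m$. For small $\ep$, Corollary~\ref{cor.many}(b) shows that $\cL<2$ on this family. Lemma~\ref{lem.lift}(a) with small $\kappa$ gives a map $\gamma:K\to X^2$ that satisfies \eqref{eq.loc}. By Proposition~\ref{prop.push}, $\gamma|_{S^m}$ extends to a map $K\to X^{b_1}$. Composing with $\ell$ shows that $\alpha$ is null-homotopic, a contradiction.
\end{proof}

If $\pi_1(M)\neq0$, then a non-contractible loop can be moved off $Z$, and the proposition applies with $m=1$. A simply connected compact $3$-manifold is a homotopy sphere. If $Z$ is empty, we take for $\alpha$ a generator of its third homotopy group. This proves Theorem~\ref{theo.main} for $n=3$, and for $n=4$ with $\pi_1(M)\neq0$.

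\subsection{Three bubbles}

Now let $n=4$ and $\pi_1(M)=0$. Homology has coefficients in $\Z_2$.

If $M$ is not a homotopy sphere, the Hurewicz theorem provides a smooth map $\alpha:S^2\to M$ with $\alpha_*[S^2]\neq0$. In this case we put $m:=2$, and $Z$ is countably $z$-rectifiable with $z=2$. In the situation of (C) we take $\alpha:S^4\to M$ of degree one, and we have $m=4$, $z=1$. In both cases
\begin{equation}\label{eq.dims}
\alpha_*[S^m]\neq0,\qquad m+3\leq d_4,\qquad (m+1)+2z<8 .
\end{equation}
We assume (H$_3$), which implies (H$_2$), and derive a contradiction.

\medskip\noindent{\bf Step 1: the parameter space.}
Let the circle act on $S^m\subset\C\times\R^{m-1}$ by rotating the first coordinate. Let $\Xi$ be the space of probability measures on $S^m$ that are supported in at most two points of one orbit. The moments embed $\Xi$ as a compact semialgebraic set. So it is a finite complex, with the Dirac measures forming a subcomplex $S^m$.

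The complement $\Xi\setminus S^m$ is a manifold of dimension $m+2$. Since $H_{m+2}(S^m)=H_{m+1}(S^m)=0$, its fundamental class lifts uniquely to a class $[\Xi]\in H_{m+2}(\Xi)$. Ordering the two points defines a double covering of $\Xi\setminus S^m$. Let $\theta\in H^1(\Xi\setminus S^m)$ be its characteristic class.

Let $W\subset\Xi\setminus S^m$ be the hypersurface on which one of the two points has a positive real first coordinate. Off $W$ we can order the points by their arguments in $(0,2\pi)$, and this order is reversed on crossing $W$. So $W$ is Poincar\'e dual to $\theta$. Near a generic point of $S^m$, the closure of $W$ is a half-space, whose boundary is reached when the weight of the point with argument $0$ tends to zero. Thus the boundary map $H_{m+1}(\Xi,S^m)\to H_m(S^m)$ gives
\begin{equation}\label{eq.cap}
\partial\bigl(\theta\cap[\Xi]\bigr)=\partial[W]=[S^m].
\end{equation}

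\medskip\noindent{\bf Step 2: the test family.}
Choose $d_0>0$ such that pairs at distance at most $d_0$ do not belong to $\cZ$. The unordered pairs $\{s,s'\}$ of distinct points on one orbit form a manifold of dimension $m+1$. We map it to the unordered pairs in $M$ by
$$\{s,s'\}\mapsto\{x,x'\}:=\{\alpha(s),\alpha(s')\}.$$
The set $Z\times Z$ is countably $2z$-rectifiable. By \eqref{eq.dims} we can perturb the map on the set where $d(x,x')>d_0/2$, so that $x$ and $x'$ never both lie in $Z$ when $d(x,x')\geq d_0$. By compactness there is then a compact set $P\subset(M\times M)\setminus\cZ$ that always contains one of the pairs $(x,x')$, $(x,x_0)$, $(x',x_0)$.

To a measure $y\in\Xi$ supported on $\{s,s'\}$ we assign the factor
$$f_y:=tf_x\vee t'f_{x'},$$
where $t,t'$ are the weights of $y$ divided by their maximum. This is continuous on $\Xi$, and $f_y=f_{\alpha(s)}$ if $y$ is the Dirac measure at $s$. Let $K$ be the cone on $\Xi$, so that $\dim K=m+3\leq d_4$. We extend the family to $K$ by the factors $t_1f_y\vee t_0f_{x_0}$ with $\max(t_0,t_1)=1$.

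Fix a small $\rho>0$, and take $\tau$ and $\Phi$ from Lemma~\ref{lem.flow} with $c=2$. For small $\ep$, Corollary~\ref{cor.many} gives
$$\cL<3\ \text{ on }K,\qquad\qquad\cL<2+\tau/2\ \text{ on }\Xi .$$
We lift the family by Lemma~\ref{lem.lift}(a), with $\kappa<\tau/2$ so small that the lift has values in $X^3$ and satisfies \eqref{eq.loc}. By Proposition~\ref{prop.push} we can change the lift away from $\Xi$ to a map $\gamma:K\to X^{2+\tau}$. Put $\gamma_1:=\Phi\circ\gamma$. It agrees with $\gamma$ on $S^m$.

\medskip\noindent{\bf Step 3: an open covering of $K$.}
By Lemma~\ref{lem.flow}(b), the open sets
\begin{align*}
A&:=\{y\in K\mid\cE(\gamma_1(y))<2\ \text{ or }\ \cL(f_{\gamma_1(y)})<2\},\\
B&:=\{y\in K\mid\cE(\gamma_1(y))>2-\tau\ \text{ and }\ \gamma_1(y)\in\cV\}
\end{align*}
cover $K$. We have $S^m\subset A$ and $S^m\cap B=\emptyset$. Let $\theta'\in H^1(B)$ be the class of the double covering $\gamma_1^*\widetilde\cV$. We claim that $\theta'=\theta$ on $B\cap\Xi$, provided that $\rho$ was chosen small enough.

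Let $y\in B\cap\Xi$. Then
$$2-\tau<\cE(\gamma(y))\leq\cE(f_y,\eta_y)<\cL(f_y)+\tau/2<2+\tau .$$
By Corollary~\ref{cor.many}(a), $\int f_y^n=2E+O(\tau)$. Hence $t$ and $t'$ are close to $1$, and $\int\min(f_x,f_{x'})^n$ is small. So $E^{-1/2}f_y^{n/2}$ is $L^2$-close to $u+u'$, where $u,u'$ are the profiles with parameters $(x,\ep)$, $(x',\ep)$, and $\int uu'$ is small. By the stability of \eqref{eq.hoelder}, $\sqrt2\,|\gamma(y)|^{q/2}$ is close to $u+u'$ as well. The same holds for $\gamma_1(y)$, by Lemma~\ref{lem.flow}(a).

All these errors tend to $0$ as $\rho\to0$ and $\ep\to0$. Thus $(u,u')$ is a representation of $\gamma_1(y)$. An ordering of $\{s,s'\}$ therefore determines a point of $\widetilde\cV$ over $\gamma_1(y)$, continuously in $y$. This identifies the two double coverings and proves the claim.

\medskip\noindent{\bf Step 4: the contradiction.}
Consider the composition
$$H_{m+2}(K)\to H_{m+2}(K,A)\cong H_{m+2}(B,A\cap B)\xrightarrow{\ \theta'\cap\ }H_{m+1}(B,A\cap B)\xrightarrow{\ \partial\ }H_m(A).$$
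It is natural for inclusions of spaces with an open covering by two sets and a cohomology class on the second set. Let $A_0\subset A\cap\Xi$ be an open regular neighborhood of $S^m$ in $\Xi$. We use the inclusions
$$(K;A,B)\supset(\Xi;A\cap\Xi,B\cap\Xi)\subset(\Xi;A\cap\Xi,\Xi\setminus S^m)\supset(\Xi;A_0,\Xi\setminus S^m).$$
By Step 3 they are compatible with $\theta'$ and $\theta$. So by \eqref{eq.cap} the composition maps the image of $[\Xi]$ to $[S^m]$. But $K$ is contractible, and hence $[S^m]=0$ in $H_m(A)$.

After subdivision there is thus a finite subcomplex $K'\subset A$ that contains $S^m$ and in which $[S^m]=0$. By the definition of $A$ and Lemma~\ref{lem.lift}(b), $\gamma|_{S^m}$ extends to a map $K'\to X^2$. By Proposition~\ref{prop.push} it even extends to a map $K'\to X^{b_1}$. Composing with $\ell$ and using \eqref{eq.loc}, we get $\alpha_*[S^m]=0$. This contradicts \eqref{eq.dims}, and Theorem~\ref{theo.main} is proved. \qed

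\begin{remark}
The restriction to $n\leq4$ enters through the error $\delta$ in Lemma~\ref{lem.one}. For $n\geq5$, curvature terms of order $\ep^4$ are no longer negligible against the attraction $\ep^{n-1}$ of Proposition~\ref{prop.two}.
\end{remark}

\section{Application to constant mean curvature hypersurfaces}\label{sec.cmc}

For $n=2$, solutions of \eqref{eq.main} correspond to periodic surfaces of constant mean curvature. A three-dimensional version of this correspondence was announced in \cite{Am2}. It follows from the solution of the Cauchy problem for parallel spinors by Ammann, Moroianu and Moroianu \cite{AMM}, and Theorem~\ref{theo.main} supplies the initial data.

\begin{corollary}
Let $M$ be a compact connected oriented $3$-manifold that is not simply connected, with any real analytic conformal class. Then there is a closed set $S\subset M$ of Hausdorff dimension at most $1$ such that $M\setminus S$ embeds conformally, with constant mean curvature, into a Ricci-flat $4$-manifold that carries a parallel spinor. The ambient manifold need not be complete.
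\end{corollary}

\begin{proof}
Choose a spin structure and an analytic metric $g_0$ in the class. Let $\phi$ be given by Theorem~\ref{theo.main}, and put $S:=\phi^{-1}(0)$. The bound on its dimension is in \cite{BMW}, or in \cite{Baer2} if $\la=0$. By elliptic regularity, $\phi$ and $g:=|\phi|^2g_0$ are analytic on $M\setminus S$.

With respect to $g$ the spinor $\phi$ has length $1$. As $n=3$, there is an endomorphism field $\mathcal A$ with $\nabla_v\phi=\mathcal A(v)\cdot\phi$. The equation $D_g\phi=\la\phi$ says that $\mathcal A$ is symmetric with trace $-\la$. By \cite[Theorem~1.1]{AMM}, an analytic spinor of this kind extends to a parallel spinor for a metric on a neighborhood of $\{0\}\times(M\setminus S)$ in $\R\times(M\setminus S)$. The Weingarten map of the hypersurface is $\pm2\mathcal A$.
\end{proof}

\appendix
\section{A selection lemma}

The following is a finite-dimensional form of a theorem of Uspenskij \cite{Usp}. We include the proof.

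\begin{lemma}\label{lem.select}
Let $K$ be a finite simplicial complex of dimension at most $d$, let $Y$ be a topological space, and let $U\subset K\times Y$ be open. Suppose that every fiber $U_y$ is non-empty and $(d-1)$-connected. Then $U\to K$ has a continuous section.
\end{lemma}

\begin{proof}
We construct finite families $\cC_0,\dots,\cC_d$ of closed subsets of $K$, such that the interiors of the members of each family cover $K$. Let $\cN_j$ be the complex whose simplices are the collections of members with a common point, at most one from each of $\cC_0,\dots,\cC_j$. Let $\cN_j(y)$ be the subcomplex spanned by the members that contain $y$. Along with $\cC_j$ we construct a map $h:\cN_j\to Y$ with $h(\cN_j(y))\subset U_y$ for all $y$. We start from $\cN_{-1}=\emptyset$.

Suppose that $h$ is defined on $\cN_{j-1}$, and let $y\in K$. The complex $\cN_{j-1}(y)$ has dimension at most $d-1$. So $h$ extends to the cone over it, with values in $U_y$. There is a closed neighborhood $C_y$ of $y$ such that, for all $y'\in C_y$, this extension has values in $U_{y'}$ and $\cN_{j-1}(y')\subset\cN_{j-1}(y)$. Let $\cC_j$ consist of finitely many $C_y$ whose interiors cover $K$. Every simplex with vertex $C_y$ lies in the corresponding cone, and this defines $h$ on $\cN_j$.

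Subdivide $K$ so that every closed vertex star lies in a member of each family. Send the barycenter of each $j$-simplex $\sigma$ to a member of $\cC_j$ that contains all simplices having $\sigma$ as a face. This defines a simplicial map from the barycentric subdivision to $\cN_d$ that takes each $y$ into $\cN_d(y)$. Its composition with $h$ is the desired section.
\end{proof}

\end{document}
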